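\documentclass[reqno]{amsart}
\usepackage{amssymb,amsmath}

\newcommand{\F}{\mathbb F}
\newcommand{\K}{\mathbb K}
\newcommand{\Z}{\mathbb Z}
\newcommand{\calf}{\mathcal F}
\newcommand{\cale}{\mathcal E}
\newcommand{\nsg}{\trianglelefteq}
\newcommand{\ee}{\mathbf e}
\newcommand{\gen}[1]{\langle #1\rangle}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Out}{Out}
\DeclareMathOperator{\Inn}{Inn}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Fr}{Fr}
\DeclareMathOperator{\wt}{wt}
\DeclareMathOperator{\hgt}{ht}
\DeclareMathOperator{\im}{Im}
\newcommand{\autf}{\Aut_{\calf}}
\newcommand{\outf}{\Out_{\calf}}
\newcommand{\step}[1]{\smallskip\noindent\textbf{#1: }}
\renewcommand{\labelenumi}{\textup{(\alph{enumi})}}

\newtheorem{Thm}{Theorem}[section]
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Lem}[Thm]{Lemma}
\newtheorem{Defi}[Thm]{Definition}
\newtheorem{Th}{Theorem}
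\renewcommand{\theTh}{\Alph{Th}}
\newtheorem{Cr}[Th]{Corollary}
\numberwithin{equation}{section}

\title{Saturated fusion systems at large primes}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 20D20. Secondary 20E42, 55R35}

\begin{document}

\begin{abstract}
We classify the reduced saturated fusion systems over all finite $p$-groups of
nilpotency class at most $c$, or of sectional rank at most $c$, for every $c\ge2$
and every prime $p>7(c+1)$. They are the direct products of fusion systems of
simple groups of Lie type in characteristic $p$ and of rank at least two, and of
members of three known families built from the polynomial representations of
$SL_2(q)$. In this range, every exotic fusion system has a composition factor
in one of the three families.
\end{abstract}

\maketitle

A saturated fusion system over a finite $p$-group $S$ is a category which
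imitates the conjugation maps between subgroups of a Sylow $p$-subgroup of a
finite group. It is called \emph{exotic} if no finite group gives rise to it.
Broto, Castellana, Grodal, Levi and Oliver \cite{BCGLO} supplied two of the basic
tools for studying these objects: a criterion for saturation, and the theorem
that constrained systems come from groups. They also raised the question of how
common exotic systems are. The problem of explaining how such systems arise at
odd primes was later posed in \cite[Question III.7.4]{AKO}. The purpose of this
paper is to answer both questions when $p$ is large compared with the nilpotency
class or the sectional rank of $S$.

The classifications at odd primes known to us restrict $S$ much more severely.
They cover the extraspecial groups of order $p^3$ \cite{RV}, groups of rank two
\cite{DRV}, groups with an abelian subgroup of index $p$ (see \cite{Ol,COS}),
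groups of maximal class \cite{GP}, various explicit families such as those in
\cite{GPSB}, and groups of small order \cite{PS}. The results closest to ours are
those of Grazian \cite{Gr2} for sectional rank three and of van Beek \cite{vB2}
for class two, both of which include small primes. Van Beek \cite{vB1} has also
treated systems generated by two essential subgroups invariant under
$\autf(S)$.

We measure the size of $S$ by the least integer $\ell(S)$ such that
	\[ [P,N_S(P);\ell(S)]\le\Fr(P)\qquad\text{for all $P\le S$,} \]
where $\Fr(P)$ is the Frattini subgroup. This number is at most the nilpotency
class of $S$ and at most its sectional rank, and it does not increase on passing
to sections.

For a power $q$ of $p$ and $n<p$, let $S_n(q)$ be a Sylow $p$-subgroup of
$\mathrm{Sym}^n(\F_q^2)\rtimes SL_2(q)$. It has order $q^{n+2}$. By a
\emph{polynomial} fusion system we mean one of the systems
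	\[ \mathcal P_n(q)\ \ (n\ge2),\qquad \mathcal R_n(q)\ \ (n\ge2),\qquad
	\mathcal Q_n(q)\ \ (n\ge3) \]
over $S_n(q)$ described in Definition \ref{D:poly}. Up to index prime to $p$, the
last two families are due to Clelland and Parker \cite{CP}. The first is obtained
from the second by removing an essential subgroup \cite{Ol,HLL,GPSB}. We refer to
those papers for exoticity, which plays no part in our proofs.

\begin{Th}\label{ThA}
Let $\calf$ be a saturated fusion system over a finite $p$-group $S$, with
$O_p(\calf)=1$. Assume that $\ell(S)\le c$ and $p>7(c+1)$, where $c\ge2$. Then
$O^{p'}(\calf)$ is a direct product of fusion systems, each of which is either
\begin{enumerate}
\item the $p$-fusion system of a finite simple group of Lie type in
characteristic $p$, of (twisted) Lie rank at least two; or
\item a polynomial fusion system.
\end{enumerate}
\end{Th}

No bound is placed on the order of $S$. The dependence of $p$ on $c$ is best
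possible up to a constant factor, as an example at the end of the paper shows.
Recall that $\calf$ is \emph{reduced} if $O_p(\calf)=1$ and
$O^p(\calf)=O^{p'}(\calf)=\calf$.

\begin{Cr}\label{CorB}
Let $S$ be a nonabelian $p$-group of class at most $c$, or of sectional rank at
most $c$, where $p>7(c+1)$. Let $\calf$ be a saturated fusion system over $S$.
\begin{enumerate}
\item $\calf$ is reduced if and only if it is a product as in Theorem \ref{ThA}.
If $\calf$ is simple, then it is of Lie type in characteristic $p$ or polynomial.
\item If $\calf$ is exotic, then one of its composition factors is polynomial.
\end{enumerate}
\end{Cr}

For example, when $p\ge29$, a simple fusion system over a $p$-group of class
three is $\mathcal P_2(q)$, $\mathcal R_2(q)$, or the system of $PSp_4(q)$,
$PSL_4(q)$ or $PSU_4(q)$. The next result shows how rare the exotic examples are.

\begin{Cr}\label{CorC}
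If $p>7N$, then up to isomorphism there are at most $2d_4(N)+d_5(N)$ simple
exotic fusion systems over groups of order $p^N$, where $d_j(N)$ is the number of
divisors of $N$ which are at least $j$.
\end{Cr}

Theorem \ref{ThA} is an analogue for fusion systems of the theorem of Larsen and
Pink \cite{LP} on finite linear groups, although the methods are different. In
Section \ref{S:small}, we show that the automizers of essential subgroups are of
Lie type and rank one. This is the one place where the proof of Theorem
\ref{ThA} uses the classification of finite simple groups, through the list of
groups with a strongly $p$-embedded subgroup. Section \ref{S:nonnormal} describes
$S$ when some essential subgroup is not normal. It starts from the local $C(G,T)$
theorem \cite{BHS}, and then climbs a normalizer tower as in Grazian's work on
pearls \cite{Gr1}. In Section \ref{S:Lie}, we recover a root system and a group
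of Lie type from the normal essential subgroups. The idea of finding a Weyl group
from the action of a torus goes back at least to Niles \cite{Ni}; see \cite{On}
for an approach through chamber systems. The two cases are combined in Section
\ref{S:product}, with the help of the commutator estimate from Frobenius's proof
of Jordan's theorem.

The following notation is used throughout. Standard facts on coprime action are
used without comment.
\begin{itemize}
\item $k$ is an algebraic closure of $\F_p$.
\item $[M,P;j]$ is the $j$-fold commutator $[M,P,\dots,P]$.
\item $\F_q(j)$ is the additive group of $\F_q$, with $\lambda\in\F_q^\times$
acting as multiplication by $\lambda^j$.
\item For a homomorphism $\gamma$ into $\Aut(P)$, we write $C_P(\gamma)$ and
$[P,\gamma]$ for $C_P(\im\gamma)$ and $[P,\im\gamma]$.
\item $X_E=O^{p'}(\autf(E))$.
\item The \emph{natural} module for $SL_2(q)$ is $\F_q^2$, regarded over $\F_p$.
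\end{itemize}

\section{A short review, and the polynomial fusion systems}\label{S:review}

Our terminology is that of \cite{AKO}. In particular, $E<S$ is \emph{essential}
in $\calf$ if it is $\calf$-centric and fully normalized, and $\outf(E)$ has a
strongly $p$-embedded subgroup. We collect the general facts which will be
needed.

\begin{Prop}\label{P:facts}
Let $\calf$ be a saturated fusion system over $S$.
\begin{enumerate}
\item $\calf$ is generated by $\autf(S)$ and the groups $X_E$, where $E$ runs
through any set of representatives for the essential subgroups up to
$\calf$-conjugacy.
\item Let $P$ be $\calf$-centric and $P\nsg R\le S$. Each $p'$-subgroup of
$\autf(P)$ which normalizes $\Aut_R(P)$ lifts isomorphically to $\autf(R)$.
\item For each essential subgroup $E$, there is a finite group $L=O^{p'}(L)$ with
Sylow $p$-subgroup $N_S(E)$, such that $C_L(E)\le E\nsg L$ and $\Aut_L(E)=X_E$.
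\item $O^{p'}(\calf)$ contains all $X_P$, and all elements of $\autf(S)$ which
restrict to an element of $X_P$ for some $\calf$-centric $P$. It is contained in
each saturated $\autf(S)$-invariant subsystem $\calf_0$ over $S$ such that
$\calf=\gen{\calf_0,\autf(S)}$.
\end{enumerate}
\end{Prop}

\begin{proof}
Point (a) is Alperin's fusion theorem \cite[I.3.3, I.3.5]{AKO}, combined with the
Frattini argument and downward induction on $|E|$. Point (b) follows from the
extension axiom and the Schur--Zassenhaus theorem, since a $p'$-automorphism of a
$p$-group is trivial if it is trivial on a self-centralizing subgroup. Point (c)
follows from \cite[Proposition C]{BCGLO}, applied to $N_\calf(E)$. For (d), see
\cite[I.7.7]{AKO}; such a subsystem $\calf_0$ is weakly normal, and hence has
index prime to $p$.
\end{proof}

Let $p\ge5$, $m\ge2$ and $\varepsilon\in\{0,1\}$, with
$n=m-1+\varepsilon<p$. Set $Y_j=\F_q(j)$ for $-1\le j\le m$, except that $Y_0$ is
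trivial if $\varepsilon=0$. Let $A=Y_0\oplus\dots\oplus Y_m$. Let $\partial$ be
the endomorphism of $A$ which kills the lowest nonzero summand and maps each
other $Y_j$ identically to $Y_{j-1}$. If $a\in Y_{-1}$ acts on $A$ as
$\exp(a\partial)$, then
	\[ S_n(q)=A\rtimes Y_{-1}. \]
Indeed, $A$ is the module $\mathrm{Sym}^n(\F_q^2)$ for $SL_2(q)$, with weight
spaces $Y_j$, and $Y_{-1}$ is a root subgroup. The given actions of
$\F_q^\times$ on the $Y_j$ define $\gamma\colon\F_q^\times\to\Aut(S_n(q))$.

The subgroup $V=Y_{-1}Y_0Y_1$ is $\F_q^2$ or the Heisenberg group of order $q^3$.
Let $K\cong SL_2(q)$ be the group of those automorphisms of $V$ which commute
with $\gamma(-1)$, centralize $Y_0$, and induce elements of $SL_2(q)$ on $V/Y_0$.
It has diagonal torus $\gamma|_V$ and Sylow $p$-subgroup $\Aut_{Y_2}(V)$.

\begin{Defi}\label{D:poly}
Let $m\ge3$ and $S=S_n(q)$. For $\Gamma\le\Aut(A)$ as below, consider the fusion
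system over $S$ generated by $\calf_S(A\rtimes\Gamma)$ and $K$. It is denoted
\begin{itemize}
\item $\mathcal P_n(q)$ if $\varepsilon=0$ and $\Gamma=\gen{Y_{-1},\im\gamma}$;
\item $\mathcal R_n(q)$ if $\varepsilon=0$ and $\Gamma=\gen{SL_2(q),\im\gamma}$;
\item $\mathcal Q_n(q)$ if $\varepsilon=1$ and $\Gamma=\gen{SL_2(q),\im\gamma}$.
\end{itemize}
\end{Defi}

The following is essentially contained in \cite{CP,GPSB}. We give a proof because
we need it for precisely these generators.

\begin{Prop}\label{P:poly}
Each polynomial fusion system $\calf$ is saturated and reduced.
\end{Prop}

\begin{proof}
Set $G=A\rtimes\Gamma$, and let $T\le\Gamma$ be the diagonal subgroup. Then $T$
normalizes $V$ and $K$, and any element of $G$ which conjugates a subgroup
$P\nleq A$ of $S$ into $S$ lies in $N_G(S)=ST$. Also, $N_S(V)=VY_2$, and two
distinct $S$-conjugates of $V$ intersect inside $A$.

Let $\mathcal H$ be the set of subgroups not $\calf$-conjugate to a proper
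subgroup of $V$. It contains $S$, $A$ and $V$, whose automorphisms generate
$\calf$. By \cite[Theorem 2.2]{BCGLO}, it suffices to check the saturation axioms
on $\mathcal H$, and to show that $\Out_S(P)\cap O_p(\outf(P))\ne1$ for each
$\calf$-centric $P<V$.

If $P\in\mathcal H$ is not conjugate to $V$, then all morphisms defined on $P$
come from $G$, and the axioms hold. The $\calf$-conjugates of $V$ are its
$S$-conjugates, and $\autf(V)=\Inn(V)KT$ has Sylow $p$-subgroup $\Aut_S(V)$. If
$\varphi\in\autf(V)$ and $N_\varphi>V$, then $\varphi$ normalizes $\Aut_S(V)$, so
it lies in $\Aut_{ST}(V)$ and extends to $S$. Finally, let $P<V$ be
$\calf$-centric. Then $P\nleq A$, so $P$ lies in just one conjugate of $V$, and
each generating morphism defined on $P$ extends to that conjugate. By induction,
each element of $\autf(P)$ extends to $\autf(V)$. Hence
$1\ne\Out_V(P)\le O_p(\outf(P))$, and $\calf$ is saturated.

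The subgroup $O_p(\calf)$ lies in all conjugates of $V$, hence in $V\cap A$.
Since it is $K$-invariant, it lies in $Y_0$. If $Y_0\ne1$, then $\Gamma$ is
irreducible on $A$. So $O_p(\calf)=1$ in all cases. Also, $O^p(\calf)=\calf$
since $S=[S,\gamma]$, and $O^{p'}(\calf)=\calf$ by Proposition \ref{P:facts}(d).
\end{proof}

\section{Small modules and their weights}\label{S:small}

From now on, $c\ge2$, $p>7(c+1)$, and $S$ is a finite $p$-group with
$\ell(S)\le c$. A finite dimensional module $M$ over $\F_p$ or $k$ for a finite
group will be called \emph{small} if $[M,P;c]=0$ for each $p$-subgroup $P$. Each
elementary abelian section of $S$ is small for any subgroup of $S$ which
normalizes it. Logarithms of $p$-elements are defined on a small module, and the
Campbell--Hausdorff formula holds within each $p$-subgroup.

By a \emph{rank one group} we mean $SL_2(q)$ or $SU_3(q)$, where $q$ is a power of
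$p$. These groups have trivial Schur multiplier for the primes considered here.
The first aim of this section is the following result.

\begin{Prop}\label{P:rankone}
If $E$ is essential in a saturated fusion system over $S$, then $X_E/\Inn(E)$ is
a central quotient of a rank one group.
\end{Prop}

We need two facts about modules, both of which will be used again later.

\begin{Lem}\label{L:res}
Let $M$ be a module in characteristic $p$ for a finite group $H$.
\begin{enumerate}
\item If a $p$-element $x$ normalizes a $p'$-subgroup $R$ which is faithful on
$M$, and $(x-1)^cM=0$, then $x$ centralizes $R$.
\item If $B<H$ is strongly $p$-embedded, and $(x-1)^{p-1}M=0$ for some $x\in B$
of order $p$, then $M^B=M^H$.
\end{enumerate}
\end{Lem}

\begin{proof}
Point (a) is a case of the Hall--Higman theorem \cite[11.1.1]{Go}. In (b),
$\gen x$ acts freely on the cosets of $B$ other than $B$. So for $v\in M^B$, we
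have $\mathrm{Tr}_B^H(v)-v\in(x-1)^{p-1}M=0$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{P:rankone}]
The group $H=X_E/\Inn(E)$ is generated by its $p$-elements and has a strongly
$p$-embedded subgroup. Hence $O_p(H)=1$, and $M=k\otimes E/\Fr(E)$ is a faithful
small module. In particular, the Sylow $p$-subgroups of $H$ have exponent $p$.

\step{Step 1} A group is of \emph{type $L_2(p)$} if each composition factor is a
$p$-group, a $p'$-group, or $PSL_2(p)$. We claim that each $H_1\le H$ with Sylow
$p$-subgroup $P$ of order $p$ is of this type. Feit \cite{Fe} proved that if a
group with nontrivial cyclic Sylow $p$-subgroups has a faithful indecomposable
module of dimension less than $2(p-1)/3$, then it is of type $L_2(p)$.

We can assume that $B=N_{H_1}(P)$ is proper, and hence strongly $p$-embedded in
$H_1$. Set $C=O_{p'}(C_{H_1}(P))$ and $M'=\End(M)$. As a module for $C\times P$,
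we have $M=\bigoplus W_i\otimes M_i$, where the $W_i$ are distinct simple
$kC$-modules. So $P$ acts nontrivially on $(M')^C=\bigoplus\End(M_i)$, which is a
$kB$-summand of $M'$. Choose an indecomposable $kB$-summand $M''$ of $(M')^C$ on
which $P$ acts nontrivially. Since $B/C\le C_p\rtimes C_{p-1}$, $M''$ is a single
Jordan block for $P$, and $\dim M''\le2c-1$. By Lemma \ref{L:res}(b) applied to
$\End(M')$, it is also a $kH_1$-summand. Its kernel is a $p'$-group, so the claim
follows from Feit's theorem.

\step{Step 2} By Lemma \ref{L:res}(a), $O_{p'}(H)$ is central. Set
$\bar H=H/O_{p'}(H)$. If the Sylow $p$-subgroups have order $p$, then $\bar H$ is
nonabelian simple, and is $PSL_2(p)$ by Step 1. Otherwise $H$ has $p$-rank at
least two. Since $p>11$, the classification of groups with a strongly
$p$-embedded subgroup \cite[\S7.6]{GLS} shows that $\bar H$ is almost simple, with
socle $PSL_2(q)$, $PSU_3(q)$ or $A_{2p}$. The last contains $A_p$, and is excluded
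by Step 1. In the other cases, $\bar H$ is the product of its socle and the
normalizer of a Cartan subgroup. The $p$-elements of this normalizer centralize
the Cartan subgroup by Lemma \ref{L:res}(a), so they lie in the socle. Thus
$\bar H$ is simple, and $H$ is a perfect central extension of it.
\end{proof}

Suppose that an abelian $p'$-group $T$ acts on a $p$-group $P$. The
\emph{weights} of $P$ are the characters $T\to k^\times$ which occur in the
factors of a $T$-invariant series with elementary abelian factors, after
tensoring with $k$. They form a multiset $\wt(P)$. Multisets are added and
compared by their multiplicities.

\begin{Lem}\label{L:wt}
Let $T$ act on a $p$-group $R$, and let $P,P'\le R$ be $T$-invariant.
\begin{enumerate}
\item $\wt(P)+\wt(P')\le\wt(R)+\wt(P\cap P')$.
\item If $\wt(P)=\wt(P')$ and these weights occur just once in $R$, then $P=P'$.
\item If $\wt(R)$ has no repetitions, then each invariant abelian section of $R$
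is elementary, and each $p$-automorphism of $R$ commuting with $T$ is trivial.
\end{enumerate}
\end{Lem}

\begin{proof}
Let $Z$ be a minimal nontrivial $T$-invariant subgroup of $Z(R)$, and use
induction on $\bar R=R/Z$. If $P$ or $P'$ contains $Z$, then $P\cap P'$ maps onto
$\bar P\cap\bar P'$. Otherwise, the two liftings of $\bar P\cap\bar P'$ differ by
an equivariant homomorphism to $Z$, with kernel $P\cap P'$. This gives (a), and
(b) follows.

The $p$-th power map of a nonelementary abelian group produces a repeated weight.
An automorphism as in (c) is trivial on $Z$, and on $\bar R$ by induction. So it
is given by an equivariant homomorphism $\bar R\to Z$, which must be trivial.
\end{proof}

Let $\K$ be a field of order $p^f$, and let $\Sigma$ be the set of its embeddings
in $k$. Each $w\in\Z^\Sigma$ defines a character
$\lambda\mapsto\prod\sigma(\lambda)^{w_\sigma}$ of $\K^\times$. Then
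\begin{equation}\label{E:digits}
\text{if this character is trivial and all $|w_\sigma|<p-1$, then $w=0$.}
\end{equation}
Indeed, $\sum_{i=0}^{f-1}w_ip^i$ is then a multiple of $p^f-1$ of smaller absolute
value. So it is zero, and the $w_i$ vanish in turn. In every comparison of such
characters below, the exponents differ by at most $4(c+1)<p-1$. We therefore
identify the characters with their exponent vectors. Write $\ee_\sigma$ for the
basis vectors and $\deg w=\sum w_\sigma$, and call $w$ \emph{antidominant} if all
$w_\sigma\le0$. For $0<|j|<p-1$, the module $\F_q(j)$ is simple, with distinct
weights $j\ee_\sigma$.

Let $K$ be a rank one group. Set $\K=\F_q$ if $K=SL_2(q)$, and $\K=\F_{q^2}$ if
$K=SU_3(q)$. Then $K$ is the group of $\F_p$-points of a product $\mathbf K$ of
copies of $SL_2(k)$ or $SL_3(k)$, whose simple roots $\alpha_\sigma$ are indexed
by $\Sigma$ and whose weight lattice is $\Z^\Sigma$. The diagonal torus of $K$ is
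parametrized by
	\[ h(\lambda)=\prod_\sigma\alpha_\sigma^\vee(\sigma\lambda)
	\qquad(\lambda\in\K^\times). \]
Let $U$ be the upper unitriangular subgroup. Its weights are the positive roots,
and those of the simple module $U/\Fr(U)\cong\K$ are the $\alpha_\sigma$. The
Borel subgroup $Uh(\K^\times)$ is strongly $p$-embedded. An automorphism of $K$, or
of a central quotient, which normalizes $U$ and centralizes the torus is diagonal.
Diagonal automorphisms correspond bijectively to the scalars by which they act on
$U/\Fr(U)$.

\begin{Lem}\label{L:strings}
Let $\bar K$ be a central quotient of $K$. Assume it is normal in a group
$\bar KT$, where $T$ is an abelian $p'$-group which normalizes $U$ and contains
the image of $h$. Regard the $\alpha_\sigma$ also as weights of $T$. Let $M$ be a
small $k[\bar KT]$-module.
\begin{enumerate}
\item Each weight $\chi$ of $M$ restricts along $h$ to a vector $w(\chi)$ with
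$|w_\sigma(\chi)|<c$. The weights of $M/[M,U]$ are antidominant.
\item For each $\sigma$, $\wt(M)$ is a sum of \emph{$\sigma$-strings}
$\{\chi,\chi\alpha_\sigma,\dots,\chi\alpha_\sigma^j\}$ with $j=-w_\sigma(\chi)$. So
it is invariant under $s_\sigma\colon\chi\mapsto\chi\alpha_\sigma^{-w_\sigma(\chi)}$.
An antidiagonal element of $\bar K$ normalizes $T$, and permutes the weights of
$M$ as the longest element of the Weyl group $\gen{s_\sigma}$ of $\mathbf K$.
\item If $M'\subseteq M$ is invariant under $T$ and $Z(U)$, then the sum of the
degrees of its weights is nonnegative.
\end{enumerate}
\end{Lem}

\begin{proof}
We can assume that $M$ is simple. The simple $kK$-modules are the restrictions of
the simple $\mathbf K$-modules $L(\mu)$ with $0\le\mu_\sigma<p$
\cite[\S13]{St}. They are invariant under diagonal automorphisms, so $M|_K$ is
homogeneous. An eigenvector for $T$ in $M^U$ generates a simple $kK$-submodule
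which is $T$-invariant. Hence $M=L(\mu)$. By Schur's lemma, each element of $T$
acts as a scalar multiple of an element of the maximal torus of $\mathbf K$.

We claim that $\deg\mu<c$. The module $L(\mu)$ is a tensor product over the simple
factors of $\mathbf K$. Each partial tensor product embeds in $M$ as a
$U$-module, and so is small. For a factor $SL_2$, this gives $\mu_\sigma<c$. For a
factor $SL_3$ with highest weight $(a,b)$, the extremal vector of weight
$(-a,a+b)$ is a highest weight vector, of weight $b$, for the subgroup $SL_2$
belonging to the highest root. So $b<c$, and similarly $a<c$.

Let $\mathbf K_0\cong SL_2(k)$ be diagonally embedded in the product of the
highest root subgroups, in such a way that it meets $K$ in $SL_2(p)$. A weight
$w$ restricts to the weight $\deg w$ of $\mathbf K_0$. If $\deg\mu\ge c$, then
some partial tensor product has highest $\mathbf K_0$-weight $d$ with
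$c\le d<3c$. It then has a composition factor $\mathrm{Sym}^d$, on which an element
of $Z(U)$ has a Jordan block of size $d+1>c$. This proves the claim.

It follows that all weights satisfy $|w_\sigma|<c$ and $|\deg w|<c$. So all
composition factors of $M$, for $\mathbf K_0$ and for each simple root subgroup
$SL_2$, have the form $\mathrm{Sym}^j$ with $j<c$. This gives (b). It also gives
(c), since the nonzero subspaces of $\mathrm{Sym}^j$ invariant under a nontrivial
upper unitriangular matrix have weights $j,j-2,\dots,j-2i$. Finally, $M/[M,U]$ is
the lowest weight space, since $U$ fixes only one line in the dual module.
\end{proof}

\section{Essential subgroups which are not normal}\label{S:nonnormal}

In this section, $\calf$ is any saturated fusion system over $S$. We call an
essential subgroup $E$ \emph{natural} if $X_E/\Inn(E)\cong SL_2(q)$, and $X_E$ has
just one noncentral chief factor in $E$, which is the natural module. Our aim is
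to show that every nonnormal essential subgroup is natural, and forces $S$ to have
the following shape.

\begin{Defi}\label{D:type}
Let $P\le S$ and $\gamma\colon\F_q^\times\to\Aut(P)$, and set $D=C_P(\gamma)$. For
$2\le m\le c+1$, we say that $(P,\gamma)$ has \emph{type $m$} if there are
$\gamma$-invariant subgroups $Y_j\cong\F_q(j)$, for $j=-1,1,2,\dots,m$, such that
\begin{enumerate}
\item $D$ centralizes each $Y_j$, and $Y_1,\dots,Y_m$ centralize each other;
\item $Y_1\cdots Y_mD$ is normal in $P$, with complement $Y_{-1}$; and
\item $[Y_{-1},Y_j]\ne1$ for $2\le j\le m$.
\end{enumerate}
We then set $P^\circ=[P,\gamma]$, $Y_0=P^\circ\cap D$, $A=Y_0Y_1\cdots Y_m$, and
$V=Y_{-1}Y_0Y_1$.
\end{Defi}

\begin{Thm}\label{T:nonnormal}
\begin{enumerate}
\item Each essential subgroup which is not normal in $S$ is natural.
\item Each natural essential subgroup is $\calf$-conjugate to an essential
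subgroup $E$ with the following properties. There is
$\gamma\colon\F_q^\times\to\autf(S)$ such that $(S,\gamma)$ has type $m\le c$ and
$E=VD$. Also, $X_E=\Inn(E)K$, where $K\cong SL_2(q)$ centralizes $D$, normalizes
$V$, acts naturally on $V/Y_0$, and has diagonal torus $\gamma|_E$.
\end{enumerate}
\end{Thm}

A pair $(E,\gamma)$ as in (b) will be called \emph{standard}. For such a pair,
$E\nsg S$ if and only if $m=2$. The proof of the theorem requires three lemmas.

\begin{Lem}\label{L:type}
Let $(P,\gamma)$ have type $m$. Then $A$ is elementary abelian, $Y_0\le Z(P)$, and
$m\le c$. The identifications of the $Y_j$ with $\F_q$ can be chosen so that
$\log(a)$, for $a\in Y_{-1}$, sends $b\in Y_j$ to $ab\in Y_{j-1}$ for $1\le j\le m$,
where $Y_0$ is a quotient of $\F_q$. In particular:
\begin{enumerate}
\item $P^\circ=\gen{Y_{-1},Y_m}$, and $Z(P^\circ)$ is $Y_0$ if $Y_0\ne1$, and $Y_1$
otherwise;
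\item $P/[P,P,P]$ is the direct product of the image of $D$ and a Heisenberg group
of order $q^3$ generated by the images of $Y_{-1}$ and $Y_m$; and
\item if $|Y_0|\in\{1,q\}$, then $(P^\circ,\gamma)$ is the pair $(S_n(q),\gamma)$
of Section \ref{S:review}.
\end{enumerate}
\end{Lem}

\begin{proof}
The group $P^\circ$ is generated by the $Y_j$ for $j\ne0$. So it commutes with $D$,
and $Y_0$ is central. Thus $A$ is abelian and normal of index $q$ in $P^\circ$. It
is therefore the normal closure of $Y_1\cdots Y_m$, and is elementary. The map
$(a,b)\mapsto\log(a)b$ from $Y_{-1}\times Y_j$ to $A$ is biadditive and
equivariant. Since $j\ee_\sigma-\ee_\tau$ is a weight of $A$ only when
$\sigma=\tau$, it factors through the product $ab\in\F_q(j-1)$, and takes values
in $Y_{j-1}$. The resulting map $\F_q(j-1)\to Y_{j-1}$ is an isomorphism for
$j\ge2$ by Definition \ref{D:type}(c). It is onto for $j=1$ since $A$ is the
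normal closure just mentioned. Hence $[A,Y_{-1};m-1]\ne1$, so $m\le c$. The other
statements follow at once.
\end{proof}

\begin{Lem}\label{L:KS}
Let $P=H\times C$ be a section of $S$, where $H$ is the Heisenberg group over
$\F_q$, and set $R=Z(H)\times C$. Each automorphism of $P$ which normalizes $R$ is
semilinear on $P/R=\F_q^2$. Each $y\in S$ which normalizes the section $P$
normalizes $R$, and is linear on $P/R$.
\end{Lem}

\begin{proof}
The subgroups $R$ and $HZ(P)$ are the centralizers of each other. An automorphism
which normalizes them permutes the centralizers in $HZ(P)$ of its noncentral
elements. So it permutes the $\F_q$-lines of $P/R$, and is semilinear.

The group $H$ is directly indecomposable. By the Krull--Remak--Schmidt theorem,
$y$ permutes the subgroups $H_iZ(P)/Z(P)$, where $H_i$ runs through the nonabelian
factors in a decomposition of $P$ into indecomposables which includes $H$. Their
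direct product is $P/Z(P)$. A nontrivial orbit would give a Jordan block of size
at least $p$ on the Frattini quotient of this group. So $y$ normalizes $HZ(P)$.
Finally, $y$ fixes a nonzero vector of $P/R$, and acts on the line it spans as a
field automorphism. If this were nontrivial, the normal basis theorem would again
give a Jordan block of size at least $p$.
\end{proof}

When a $p$-group $P$ acts on a module, we write $J(P)$ for the image of its
augmentation ideal, with $J(P)^0$ understood to be the scalars.

\begin{Lem}\label{L:degree}
Let $M$ be a small module for $V\rtimes SL_2(q)$, where $V$ is natural. Let
$x\in V$, and let $u\in SL_2(q)$ be a $p$-element with $[u,x]\ne1$. If $1\le i<c$
and $(xu-1)^{i+1}M=0$, then $J(V)^iM=0$.
\end{Lem}

\begin{proof}
Use the basis $[u,x],x$ of $V$, so that
$u=\left(\begin{smallmatrix}1&1\\0&1\end{smallmatrix}\right)$ and
$u'=\left(\begin{smallmatrix}1&0\\1&1\end{smallmatrix}\right)$ fixes $x$. These
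generate $K_0=SL_2(p)$. In $\End(M)$, set $t=\log x$, $e=\log u$ and $v=et-te$.
Then $v$ commutes with $t$ and $e$, and $\log(xu)=t+e-v/2$ is conjugate to $t+e$
by a power of $x$. So $(t+e)^{i+1}=0$.

Conjugating by the torus of $K_0$ gives $(t+\mu e)^{i+1}=0$ for each nonzero cube
$\mu\in\F_p$. There are more than $i+1$ of these, so the coefficient of $\mu$
vanishes:
	\[ 0=\sum_{j=0}^it^jet^{i-j}=(i+1)t^ie+\tbinom{i+1}2t^{i-1}v
	=\tfrac{i+1}2\,(t^ie+et^i). \]
Thus $ut^i=t^iu^{-1}$, while $u't^i=t^iu'$. The subgroup
$\{(g,g')\mid gt^i=t^ig'\}$ of $K_0\times K_0$ therefore contains $(u,u^{-1})$ and
$(u',u')$, and projects onto both factors. Now $(uu'^{-1})^6=1$, while
$(u^{-1}u'^{-1})^6$ has trace $322\ne\pm2$ and so is noncentral. Hence this
subgroup is all of $K_0\times K_0$. In particular, $t^i$ commutes with the torus,
which acts on it by $\lambda^{-i}$. So $t^i=0$. Since $SL_2(q)$ is transitive on
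$V\smallsetminus1$, we get $(\log x')^i=0$ for all $x'\in V$, and the lemma follows
by polarization.
\end{proof}

We use the following case of the local $C(G,T)$ theorem of Bundy, Hebbinghaus and
Stellmacher \cite{BHS}.
\begin{quote}
\emph{Let $p\ge5$, and let $G$ be a finite group with $C_G(O_p(G))\le O_p(G)$.
Assume that $G$ is not generated by the normalizers of the nontrivial
characteristic subgroups of a Sylow $p$-subgroup. Then $G$ has a subnormal
subgroup $G_1=O^p(G_1)$ such that $W=O_p(G_1)$ is elementary abelian,
$W=[W,G_1]$, $G_1/W\cong SL_2(q)$, and $W/C_W(G_1)$ is the natural module.}
\end{quote}
The action of the central involution of $SL_2(q)$ shows that $C_W(G_1)=1$ here.

\begin{proof}[Proof of Theorem \ref{T:nonnormal}(a)]
Let $E$ be essential with $N=N_S(E)<S$, and let $L$ be as in Proposition
\ref{P:facts}(c). Choose $y\in N_S(N)\smallsetminus N$. Let $Q$ be the largest
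subgroup of $E$ normalized by both $L$ and $y$, and set $\bar L=L/Q$. Then
$\bar E\ne1$.

Choose a maximal series of subgroups of $Q$ invariant under $L$ and $y$, and let
$M$ be any of its factors. It is elementary abelian, is centralized by $Q$, and
is small for both $L$ and $N\gen y$. In each of two cases, we show that $O^p(L)$
centralizes $M$.

\step{Case 1} Assume that $C_{\bar L}(\bar E)$ maps onto $L/E$. Then
$\bar L=\bar E\times\bar K$ with $\bar K\cong L/E$, and $\bar N=\bar E\times U$. Set
$Z_1=\Omega_1Z(\bar E)$, so that $\Omega_1Z(\bar N)=Z_1\times Z(U)$. By the choice
of $Q$, $Z_1$ is not invariant under $y$. So the logarithm of the action of $y$ on
$\Omega_1Z(\bar N)$ sends some $x\in Z_1$ to $x'u$, where $x'\in Z_1$ and
$1\ne u\in Z(U)$.

In $\End(M)$, set $\eta=\log y$, $t=\log x$ and $b=\log(x'u)$. Then
$\eta t-t\eta=b$ and $bt=tb$, so
	\[ \eta t^j-t^j\eta=jbt^{j-1}. \]
For $1\le j\le c$, it follows that $b$ maps $M_j=\ker t\cap t^{j-1}M$ into
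$M_{j+1}$. The $M_j$ are $\bar L$-submodules, since $x$ is central. So each
$M_j/M_{j+1}$ is centralized by the normal closure of $x'u$, which contains
$\bar K$. Since $\ker t^{j+1}/\ker t^j$ embeds in $\ker t=M_1$ for all $j$, the
perfect group $\bar K$ centralizes $M$.

Thus $O^p(L)$ stabilizes a series of $E$, and so centralizes $E$. This contradicts
$C_L(E)\le E$, and Case 1 does not occur.

\step{Case 2} Now $C_{\bar L}(\bar E)=Z(\bar E)\times O_{p'}(\bar L)$, since $L/E$
is quasisimple. No nontrivial characteristic subgroup of $\bar N$ is normal in
$\bar L$, and all proper overgroups of $\bar N$ lie in $N_{\bar L}(\bar N)$. So the
local $C(G,T)$ theorem applies to $\bar L/O_{p'}(\bar L)$. It shows that
$L/E\cong SL_2(q)$, that $O_{p'}(\bar L)=1$, and that $V=\bar E\cap O^p(\bar L)$ is
natural. Taking the centralizer of an involution, we obtain
	\[ \bar L=(V\rtimes K)\times C,\qquad \bar E=V\times C,\qquad
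	\bar N=H\times C, \]
where $K\cong SL_2(q)$ and $H=V\rtimes U$.

By Lemma \ref{L:KS}, $y$ normalizes $Z(H)C$, and acts on $\bar N/Z(H)C$ as a
transvection which moves the line of $V$. After replacing $y$ by a power prime to
$p$, we can assume that the image of this line is not the line of $U$. Then
$\bar E^y$ contains $C$, and an element $xu$ with $x\in V$, $u\in U$ and
$[u,x]\ne1$.

Let $d<c$ be maximal such that $J(\bar E)^dM\ne0$. Then
$J(\bar E)^dM=\sum_iJ(V)^iJ(C)^{d-i}M$. For $1\le i\le d$, we have
	\[ (xu-1)^{i+1}J(C)^{d-i}M\subseteq J(\bar E^y)^{d+1}M=0. \]
So $J(V)^iJ(C)^{d-i}M=0$ by Lemma \ref{L:degree}. Hence
	\[ J(\bar E)^dM=J(C)^dM\subseteq J(\bar E^y)^dM. \]
The two ends have the same dimension, so this nonzero subspace is invariant under
both $L$ and $y$. It is therefore $M$, and $d=0$. Thus $E$ and $E^y$ centralize
$M$, and so does their normal closure $L$.

It follows that $V$ is the only noncentral chief factor of $L$ in $E$.
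\end{proof}

\begin{proof}[Proof of Theorem \ref{T:nonnormal}(b)]
Let $E$ be natural, and let $L$ be as before. We first construct $\gamma$ on
$N_S(E)$, and then extend it one normalizer at a time.

\step{Step 1} Let $z\in L$ be an involution, and set $V=[E,z]\nsg L$ and
$D=C_E(z)$. Then $E=VD$ and $L=EC_L(z)$. Since $z$ inverts $V/\Fr(V)$, this is the
noncentral chief factor, and $z$ centralizes $\Fr(V)$. So does its normal closure
$V\gen z$. Hence each coset of $\Fr(V)$ in $V$ contains exactly one element
inverted by $z$. These elements generate $V$, and $D$ fixes each coset, so
$[V,D]=1$.

The group $K=O^p(C_L(z))$ stabilizes a series of $D$, and so centralizes $D$. It is
a perfect central extension of $SL_2(q)$. Hence $K\cong SL_2(q)$ and
$C_L(z)=D\times K$. Thus $N_S(E)=EY_2$ for a Sylow $p$-subgroup $Y_2$ of $K$. Let
$\gamma$ be conjugation by a diagonal torus of $K$ normalizing $Y_2$. The two
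lines $\F_q(\pm1)$ in $V/\Fr(V)$ have abelian preimages in $V$, since
$\ee_\sigma+\ee_\tau\ne0$. Let $Y_{\pm1}$ be the subgroups of elements inverted by
$z$ in these preimages. Then $Y_2$ centralizes $Y_1$, and $(N_S(E),\gamma)$ has
type $2$.

\step{Step 2} Assume inductively that $\gamma\colon\F_q^\times\to\autf(P)$ extends
this torus, and that $(P,\gamma)$ has type $m$. Set $P_j=Y_{-1}Y_1\cdots Y_jD$, so
that $P_1=E$ and $P_m=P$. Assume also that for $j<m$, $P_j$ is fully normalized
with normalizer $P_{j+1}$. All of this is preserved by any morphism in
$\Hom_\calf(P,S)$, so we can take $P$ to be fully normalized. If $P=S$, we are
done. Otherwise, set $P^+=N_S(P)$.

Set $R=Y_1\cdots Y_{m-1}D$, and let $\Gamma$ be its stabilizer in $\outf(P)$. By
Lemmas \ref{L:type}(b) and \ref{L:KS}, $\Gamma$ contains $\Out_S(P)$ and acts
semilinearly on $P/R=Y_{-1}\oplus Y_m$, and its $p$-elements act linearly. The
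stabilizer of the line $Y_{-1}=P_{m-1}/R$ is a $p'$-group. Otherwise, by Sylow's
theorem, some $\Gamma$-conjugate of $P_{m-1}$ would have normalizer larger than
$P$. So the kernel $\Gamma_0$ of the action is a $p'$-group. By Lemma
\ref{L:res}(a), applied to $P/\Fr(P)$, it commutes with $\Out_S(P)$.

Each nontrivial $p$-element of $\Gamma$ thus acts as a transvection whose axis is
not $Y_{-1}$. Suppose that some axis is different from $Y_m$. Its orbit under
$\gamma$ contains at least $(q-1)/(m+1)>1$ lines. By Dickson's classification of
the subgroups of $SL_2(q)$, the transvections then generate a subgroup
$SL_2(q_0)$, with $q_0+1$ axes, where $\F_{q_0}\subseteq\F_q$. Since $Y_{-1}$ is not
an axis, $p\le q_0\le\sqrt q$. But then $q-1\le(m+1)(\sqrt q+1)$, so $p\le m+2$,
which is false.

So all axes are equal to $Y_m$. Hence $\Gamma_0\times\Out_S(P)$ is normal in
$\Gamma$, and so is $\Out_S(P)$. The latter is a nonzero $\gamma$-invariant
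subgroup of $\Hom_{\F_q}(Y_{-1},Y_m)=\F_q(m+1)$. By Proposition \ref{P:facts}(b),
$\gamma$ extends to $P^+$, and $P^+/P\cong\F_q(m+1)$.

\step{Step 3} It remains to show that $(P^+,\gamma)$ has type $m+1$. The quotient
$P^+/RY_m$ has weights $-\ee_\sigma$ and $(m+1)\ee_\sigma$. None of these is a sum
of two of them, so the quotient is abelian, and splits into its two simple
constituents. Let $R^+\nsg P^+$ be the preimage of $\F_q(m+1)$, and set
$Y=[R^+,\gamma]$.

The weights of $Y/[Y,Y]$ are among the $j\ee_\sigma$ with $1\le j\le m+1$. By
induction along the lower central series, $Y$ has no zero weight. So it has each
of these weights exactly once. The subgroup $Y\cap P=Y_1\cdots Y_m$ is abelian with
quotient $\F_q(m+1)$. Any weight of $[Y,Y]/[Y,Y,Y]$ would therefore have degree
greater than $m+1$, so $Y$ is abelian. By Lemma \ref{L:wt}(c),
$Y=Y_1\times\dots\times Y_{m+1}$ with $Y_{m+1}\cong\F_q(m+1)$, and $D$ centralizes
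$Y$. Finally, $R^+=YD$, and $[Y_{-1},Y_{m+1}]\ne1$ because $Y_{m+1}$ moves the line
$Y_{-1}$ of $P/R$. This completes the induction.
\end{proof}

\section{Normal essential subgroups determine a group of Lie type}\label{S:Lie}

We now turn to essential subgroups which are normal in $S$. The results will be
applied to a subsystem not yet known to be saturated, so we state them in terms of
generators.

\begin{Defi}
A \emph{rank one datum} over $S$ is a triple $(E,X,\gamma)$, together with a rank
one group $K$ and an epimorphism $K\to X/\Inn(E)$ with central kernel, such that
\begin{enumerate}
\item $C_S(E)\le E\nsg S$, and $X\le\Aut(E)$ has Sylow $p$-subgroup $\Aut_S(E)$;
\item $U$ is mapped onto $\Out_S(E)\cong S/E$; and
\item $\gamma\colon\K^\times\to\Aut(S)$ is a homomorphism such that each
$\gamma(\lambda)$ restricts to an element of $X$ lying over the image of
$h(\lambda)$.
\end{enumerate}
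\end{Defi}

\begin{Thm}\label{T:Lie}
Let $(E_i,X_i,\gamma_i)$, for $i\in I$, be rank one data over $S$, with the $E_i$
distinct. Assume that the images of the $\gamma_i$ generate an abelian group $T$
which normalizes each $E_i$ and each $X_i$. Assume also that no nontrivial normal
subgroup of $S$ contained in $\bigcap E_i$ is invariant under $T$ and all the
$X_i$. Then the fusion system over $S$ generated by $T$ and the $X_i$ is that of a
direct product of simple groups of Lie type in characteristic $p$, each of Lie
rank at least two.
\end{Thm}

We first record what Lemma \ref{L:strings} says about a single datum.

\begin{Lem}\label{L:datum}
Let $(E,X,\gamma)$ be a rank one datum, and take weights with respect to $\gamma$.
\begin{enumerate}
\item All weights of $S$ satisfy $|w_\sigma|\le c$. The weights of $S/\Fr(S)$ are
the $\alpha_\sigma$, together with antidominant weights with entries greater
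than $-c$.
\item If $R\nsg S$ is $\gamma$-invariant and $S/R$ has no antidominant weight, then
$E\le R$.
\item If $P\nleq E$ is $\gamma$-invariant, then the degrees of its weights have
positive sum.
\end{enumerate}
\end{Lem}

\begin{proof}
The chief factors of $X$ in $E$, and also $E/\Fr(E)$, are small modules for $K$.
The weights of $S/E$ are the positive roots. So (a) follows from Lemma
\ref{L:strings}(a). If $E\nleq R$ in (b), then $ER/[E,S]\Fr(E)R$ is a nontrivial
section of $S/R$ with antidominant weights. In (c), the image of $P$ in $U$ is a
nontrivial invariant subgroup, and so contains $Z(U)$. Its weights have positive
degree. Now apply Lemma \ref{L:strings}(c) to the factors obtained by intersecting
$P$ with a chief series of $E$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T:Lie}]
Let $K_i$ and $\Sigma_i$ be the rank one group and the set of embeddings belonging
to the $i$-th datum, and set $\Delta=\coprod\Sigma_i$. Let $\Psi=\wt(S)$, with
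respect to $T$. By restricting along all the $\gamma_i$, we regard $\Psi$ as a
multiset in $\Z^\Delta$. By \eqref{E:digits}, if the product of two weights is a
weight, then it corresponds to the sum of their vectors.

\step{Step 1} We construct a root system. For each $a\in\Delta$, there is a weight
$\alpha_a$ of $S/\Fr(S)$, with $a$-th coordinate $2$. Set $s_a(w)=w-w_a\alpha_a$.
If $a\in\Sigma_i$, then $s_a$ preserves $\wt(E_i)$ by Lemma \ref{L:strings}(b), and
permutes the weights of $S/E_i$ other than $\alpha_a$. Thus
\begin{equation}\label{E:inv}
s_a\text{ preserves the multiset }\Psi-\{\alpha_a\}.
\end{equation}
So $W=\gen{s_a\mid a\in\Delta}$ permutes the set $\Psi\cup-\Psi$, and acts as a
finite group on its real span. Choose an invariant inner product there. Then
$w_a=2(w,\alpha_a)/(\alpha_a,\alpha_a)$.

Suppose that $\alpha_a=\alpha_b$ for some $a\in\Sigma_i$ and $b\in\Sigma_j$. Taking
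$p$-th powers of characters shows that $\Sigma_i$ and $\Sigma_j$ give the same set
of roots. By the formula for $w_a$, a weight is then antidominant for $\gamma_i$ if
and only if it is antidominant for $\gamma_j$. So $E_i=E_j$ by Lemma
\ref{L:datum}(b), and $i=j$.

By Lemma \ref{L:datum}(a), it follows that $(\alpha_a,\alpha_b)\le0$ whenever
$a\ne b$. By \eqref{E:inv}, the sum of the elements of $\Psi$ has positive inner
product with each $\alpha_a$. Hence the $\alpha_a$ are linearly independent. They
form a base of a reduced root system $\Phi$, with weight lattice $\Z^\Delta$ and
Weyl group $W$. The $p$-th power map induces a diagram automorphism $\pi$ whose
orbits are the $\Sigma_i$.

By \eqref{E:inv}, $\Psi_0=\Psi-\Phi^+$ is $W$-invariant. Its multiplicities are
nonnegative, since each positive root is conjugate to a negative one.

\step{Step 2} We show that $\Psi_0$ is empty. Let $\Phi_i^+=\wt(S/E_i)$ be the set
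of positive roots supported on $\Sigma_i$, and let $r_i$ be the longest element of
$\gen{s_a\mid a\in\Sigma_i}$. The $r_i$ generate the fixed subgroup $W^\pi$, which
contains the longest element $w_0$ \cite[\S1]{St}.

By Lemma \ref{L:strings}(b) and the conjugacy of complements to $\Inn(E_i)$ in
$\Inn(E_i)T$, an antidiagonal element of $K_i$ lifts to some $\omega_i\in X_i$ which
normalizes $T|_{E_i}$. For each $T$-invariant $P\le E_i$, the subgroup
$\omega_i(P)$ is $T$-invariant, with weights $r_i\wt(P)$. Also, by Lemma
\ref{L:wt}(a),
\begin{equation}\label{E:cut}
\wt(P)=\Psi_0+\Phi',\ \ \Phi_i^+\subseteq\Phi'\subseteq\Phi^+
\quad\Longrightarrow\quad\wt(P\cap E_i)=\Psi_0+(\Phi'\smallsetminus\Phi_i^+).
\end{equation}

For $w\in W^\pi$, we construct a $T$-invariant subgroup $P_w$ with weights
$\Psi_0+(\Phi^+\cap w\Phi^+)$, by induction on the length of $w$. Set $P_1=S$. If
$w\ne1$, choose $i$ such that $w=r_iw'$ with $w'$ shorter and
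$\Phi_i^+\subseteq w'\Phi^+$. Then $P_w=\omega_i(P_{w'}\cap E_i)$ has the required
weights by \eqref{E:cut}. In particular, $Q=P_{w_0}$ has weights $\Psi_0$.

The sum of the elements of $\Psi_0$ is $W$-invariant, and hence zero. By Lemma
\ref{L:datum}(c), each $T$-invariant subgroup with weights $\Psi_0$ lies in every
$E_i$. So the $\omega_i$ permute these subgroups. If $P$ and $P'$ are two of them,
then $\Xi=\Psi_0-\wt(P\cap P')$ is contained in $\Phi^+$ by Lemma \ref{L:wt}(a).
Applying the same argument to their images under a suitable product of the
$\omega_i$ gives $w_0\Xi\subseteq\Phi^+$. So $\Xi$ is empty, and $P=P'$. Hence
$\omega_i(Q)=Q$ for all $i$, and by induction $Q\le P_w$ for all $w$.

Write $\wt(N_S(Q))=\Psi_0+\Phi'$. The subgroup $P_{r_iw_0}$ has weights
$\Psi_0+\Phi_i^+$, and meets $E_i$ in $Q$ by \eqref{E:cut}. So it normalizes $Q$,
and $\Phi_i^+\subseteq\Phi'$. Since $N_{E_i}(Q)$ is $\omega_i$-invariant,
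\eqref{E:cut} shows that $r_i$ preserves $\Phi'\smallsetminus\Phi_i^+$, and hence
also $\Phi^+\smallsetminus\Phi'$. The last set is thus invariant under $w_0$, and
is empty. So $Q\nsg S$, and $Q$ is invariant under
$X_i=\gen{\Aut_S(E_i),\omega_i}$ for all $i$. By hypothesis, $Q=1$ and
$\Psi=\Phi^+$.

\step{Step 3} We identify $S$. Each positive root has a positive coordinate. So by
Lemma \ref{L:datum}(a), the weights of $S/\Fr(S)$ are exactly the simple roots. By
Lemma \ref{L:wt}(c), $\Fr(S)=[S,S]$. The weights of the $j$-th lower central
quotient are therefore the roots of height $j$, and the class $d$ of $S$ is the
maximal height of a root. For $j=\lceil(d+1)/2\rceil$, the $j$-th term of the lower
central series is abelian, and hence elementary. Since $\ell(S)\le c$, we get
$d-j<c$, and so
	\[ d\le2c. \]
In particular, $p$ exceeds the Coxeter number of each component of $\Phi$.

Let $\mathfrak s$ be the Lie ring of $S$ under the Lazard correspondence. Since
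there are no repeated weights, $p\mathfrak s=0$. The Lie algebra
$\mathfrak s\otimes k=\bigoplus_{\beta\in\Phi^+}kx_\beta$ is graded by the root
lattice, and is generated by the $x_a=x_{\alpha_a}$. By Hilbert's Theorem 90, we can
choose these so that the Frobenius map sends $x_a$ to $x_{\pi a}$.

Let $\mathbf G$ be the simply connected group over $k$ with root system $\Phi$, and
give it the quasisplit $\F_p$-structure defined by $\pi$. Let $G$ be its group of
rational points. Let $\mathbf U$ be the standard maximal unipotent subgroup, with
Lie algebra $\mathfrak n$. Kostant's description of $H_*(\mathfrak n;k)$ holds when
$p$ is at least the Coxeter number \cite{FP,UGA}. It shows that $\mathfrak n$ is
generated by its simple root vectors, with defining relations of weights
$\alpha_a+s_a\alpha_b$ for $a\ne b$. None of these weights is a root. So there is a
homomorphism $\mathfrak n\to\mathfrak s\otimes k$ taking the simple root vectors to
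the $x_a$. It is onto, hence bijective, and it commutes with the Frobenius maps.

Under the same bound on $p$, the exponential identifies $\mathfrak n$, with its
Campbell--Hausdorff product, with $\mathbf U$, compatibly with the torus and the
rational structure (see \cite[\S5]{Se}). We can thus identify $S$ with
$\mathbf U\cap G$. Then $\gamma_i(\lambda)$ is conjugation by
$\prod_{\sigma\in\Sigma_i}\alpha_\sigma^\vee(\sigma\lambda)$, so
$\Aut_G(S)=\Inn(S)T$. By Lemma \ref{L:wt}(b), $E_i$ is the unipotent radical of the
minimal parabolic subgroup belonging to $\Sigma_i$.

\step{Step 4} We identify $X_i$. The subgroup of $G$ generated by the root
subgroups for $\pm\Phi_i^+$ is a copy of $K_i$. Let $\rho'\colon K_i\to\Aut(E_i)$
be its conjugation action.

The sum of the coroots of $\Phi^+\smallsetminus\Phi_i^+$ is a $\pi$-invariant
cocharacter, and pairs with a root $\beta$ to give $\hgt\beta+\hgt r_i\beta$. This
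number is zero on $\Phi_i^+$, and lies between $2$ and $4c$ on the other positive
roots. Evaluating the cocharacter at a generator of $\F_p^\times$ thus gives
$\delta\in T$ which centralizes $S/E_i$ and satisfies $C_{E_i}(\delta)=1$. It
induces the trivial diagonal automorphism of $X_i/\Inn(E_i)$. So $C_{X_i}(\delta)$
is a complement to $\Inn(E_i)$ in $X_i$, and we obtain
$\rho\colon K_i\to\Aut(E_i)$ with this image.

Both $\rho$ and $\rho'$ send $h(\lambda)$ to $\gamma_i(\lambda)|_{E_i}$, and map $U$
isomorphically onto $\Aut_{C_S(\delta)}(E_i)$. After composing $\rho'$ with a
diagonal automorphism, we can assume that they agree on $U/\Fr(U)$. They then agree
on $U$ by Lemma \ref{L:wt}(c), and so on the Borel subgroup. Let $M$ and $M'$ be the
two resulting $K_i$-module structures on the Lie algebra of $E_i$. For $u\in U$,
$(u-1)^{4c-1}$ vanishes on $\Hom(M,M')$, since $d\le2c$. By Lemma \ref{L:res}(b),
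the identity map is $K_i$-linear. So $\rho=\rho'$, and
$X_i=O^{p'}(\Aut_G(E_i))$.

By the Borel--Tits theorem, the essential subgroups of $\calf_S(G)$ are among the
$E_i$. Hence $T$ and the $X_i$ generate $\calf_S(G)=\calf_S(G/Z(G))$. No simple
factor has Lie rank one, since $C_S(E_i)\le E_i$ for all $i$.
\end{proof}

\section{The product decomposition}\label{S:product}

We now have a torus for each essential subgroup. The results of the last two
sections can be combined once these tori are known to commute. For that we use the
classical argument of Frobenius.

\begin{Lem}\label{L:Frob}
Two elements $a,b$ of a finite unitary group commute if each is at distance less
than $1/2$, in the operator norm, from a scalar of modulus one.
\end{Lem}

\begin{proof}
Set $b_0=b$ and $b_{j+1}=[a,b_j]$. For any scalars $\zeta,\xi$, we have
$\|b_{j+1}-1\|\le2\|a-\zeta\|\,\|b_j-\xi\|$. So each $b_j$ is within $1/2$ of a
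scalar of modulus one, and $b_j=1$ for large $j$. Suppose that $b_{j+2}=1$. Then $a$
commutes with its conjugate by $b_j$, and the two are simultaneously
diagonalizable. Since $b_j$ takes no nonzero vector to an orthogonal one, they have
the same eigenspace for each eigenvalue. So $b_{j+1}=1$, and by downward induction
$b_1=1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{ThA}]
Fix a complement $\Theta$ to $\Inn(S)$ in $\autf(S)$. Consider all pairs
$(E,\gamma)$, with $E$ essential and $\im\gamma\le\Theta$, such that either $E$ is
natural and the pair is standard, or $E$ is not natural and $(E,X_E,\gamma)$ is a
rank one datum. The group $\Theta$ permutes these pairs. Let $\cale$ be the set of
subgroups $E$ which occur.

Each essential subgroup is $\calf$-conjugate to a member of $\cale$. For natural
subgroups, a torus in $\autf(S)$ is given by Theorem \ref{T:nonnormal}(b). The
others are normal in $S$ by Theorem \ref{T:nonnormal}(a), and a torus is given by
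Propositions \ref{P:rankone} and \ref{P:facts}(b). In both cases it can be
conjugated into $\Theta$ by an element of $\Inn(S)$.

\step{Step 1} We show that the tori generate an abelian group $T$. Fix an embedding
$k^\times\to\mathbb C^\times$, and use it to lift the faithful representation of the
$p'$-group $\Theta$ on $S/\Fr(S)$ to a unitary one.

Let $(E,\gamma)$ be one of the pairs, with field $\K$ of order $p^f$. The entries of
the $\gamma$-weights of $S/\Fr(S)$ lie in an interval of length $c+1$. This is
$[-1,c]$ for a standard pair, and $[1-c,2]$ otherwise. Choose a generator $\lambda$
of $\K^\times$ which lifts to $\exp(2\pi i/(p^f-1))$ under one of the embeddings.
The eigenvalues of $\gamma(\lambda)$ have arguments $2\pi\sum_jw_jp^j/(p^f-1)$, and
these lie in an interval of length $2\pi(c+1)/(p-1)\le2\pi/7$. So $\gamma(\lambda)$
is within $\pi/7<1/2$ of a scalar of modulus one. By Lemma \ref{L:Frob}, $T$ is
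abelian.

For a standard pair, $T$ normalizes $D$, and normalizes each $Y_j$ by Lemma
\ref{L:wt}(b). For the other pairs, $T$ normalizes $E$ by Lemma \ref{L:datum}(b). So
$T$ normalizes $E$ and $X_E$ for all $E\in\cale$. The group
$\{t\in T\mid t|_E\in X_E\}$ embeds in $N_{X_E}(\Aut_S(E))/\Aut_S(E)$, and hence is
equal to $\im\gamma$. Thus $\im\gamma$ depends only on $E$, and we fix one $\gamma$
for each $E\in\cale$.

Let $\calf_0$ be the fusion system over $S$ generated by $T$ and the $X_E$ for
$E\in\cale$. It is $\Theta$-invariant, and $\calf=\gen{\calf_0,\Theta}$ by
Proposition \ref{P:facts}(a). The largest subgroup with the following properties is
$\Theta$-invariant, and hence is normal in $\calf$. Therefore
\begin{equation}\label{E:core}
\parbox{0.8\textwidth}{no nontrivial normal subgroup of $S$ is $T$-invariant,
contained in every $E\in\cale$, and invariant under every $X_E$.}
\end{equation}
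We will show that $\calf_0$ is a product of the required form.

In Steps 2 to 5, fix $E\in\cale$ which is not normal in $S$. We use the notation of
Definition \ref{D:type} for $(S,\gamma)$, so that $m\ge3$ and $S=S^\circ D$. Let $E'$
be any other member of $\cale$, with torus $\gamma'$.

\step{Step 2} Assume that $E'$ is natural, and use primes for the corresponding
subgroups. We claim that $\gamma'$ centralizes $S^\circ$.

The subgroups $Y'_{-1}$ and $Y'_{m'}$ are simple $T$-modules, not contained in
$\Fr(S)$. By Lemma \ref{L:wt}(b), each of them either lies in $D$ or is one of
$Y_{-1}$ and $Y_m$. They do not commute. So either both lie in $D$, or
$\{Y'_{-1},Y'_{m'}\}=\{Y_{-1},Y_m\}$. In the first case, $[S,\gamma']\le D$. Then
$[S^\circ,\gamma']\le Y_0\le\Fr(S^\circ)$, and the claim follows.

In the second case, $[S,\gamma']=S^\circ$. Since $[Y_m,Y_{-1},Y_{-1}]\ne1$ and
$[Y'_{-1},Y'_{m'},Y'_{m'}]=1$, we have $Y'_{-1}=Y_{-1}$ and $Y'_{m'}=Y_m$. Hence
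$A'=A$. If $m'=m$, then
	\[ E=Y_{-1}\,[A,Y_{-1};m-1]\,C_S(S^\circ)=E', \]
contrary to assumption. So after exchanging the two pairs if necessary, $m>m'$. The
Loewy length of $A$ under $Y_{-1}$ is $m$ if $Y_0=1$ and $m+1$ otherwise, and
similarly for $m'$. It follows that $Y_0=1$ and $Y_1=Z(S^\circ)=Y'_0$. Then
$Y_1D=C_S(S^\circ)=D'$, and $E=Y'_{-1}D'$. An antidiagonal element of $K'$ maps $E$
to $Y'_1D'$, which is centralized by $Y'_2$. This is impossible, since $E$ is
$\calf$-centric.

\step{Step 3} Assume that $E'$ is not natural. We claim that $S^\circ\le E'$ or
$E'=AD$.

The Frattini quotient of $S/E'$ is a simple $T$-module. If $\gamma$ centralizes it,
then $S^\circ\le E'$. Otherwise it is covered by $Y_{-1}$ or $Y_m$. That subgroup then
maps isomorphically onto $S/E'$, and the rank one group of $E'$ is $SL_2(q)$. If the
subgroup is $Y_{-1}$, then $E'=AD$.

Suppose that it is $Y_m$. Label the simple roots of $E'$ so that $\alpha_\sigma$ has
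$\gamma$-weight $m\ee_\sigma$. The nonzero $\gamma$-weights of $E'$ are the
$j\ee_\sigma$ with $-1\le j\le m-1$, each occurring once. So a $\sigma$-string in $E'$
with more than one element has exactly two, with $\gamma$-weights $-\ee_\sigma$ and
$(m-1)\ee_\sigma$. Each noncentral chief factor of $E'$ therefore involves $Y_{-1}$,
and there is just one. Let $\mu$ be the highest weight of one of its constituents
over $k$. If $\mu_\sigma\ne0$, then $\mu_\sigma=1$, and the highest weight vector has
$\gamma$-weight $(m-1)\ee_\sigma$. This can hold for only one $\sigma$. So $E'$ is
natural, a contradiction.

\step{Step 4} Assume that $E^*=AD$ belongs to $\cale$. Parametrize its torus
$\gamma^*$ so that it acts on $Y_{-1}$ by $\lambda^2$. The group
$\Omega=\Omega_1Z(E^*)$ is a small module for $SL_2(q)$. We have
$\Omega=A\times Z_1$, where $Z_1$ is a $T$-invariant complement to $Y_0$ in
$\Omega\cap D$. Both factors are invariant under the Borel subgroup. By Lemma
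\ref{L:res}(b), applied to $\End(\Omega)$, they are invariant under $X_{E^*}$. Since
$Y_{-1}$ centralizes $E^*/A$, the group $X_{E^*}$ acts on it by inner automorphisms,
and $\gamma^*$ acts trivially.

For $\tau\ne\sigma$, the vectors $m\ee_\sigma\pm\ee_\tau$ are not $\gamma$-weights
of $A$. So the $\tau$-string through the corresponding weight of $Y_m$ has one
element. Hence $\gamma^*$ acts on $Y_m$ by $\lambda^{-n}$, for some integer $n$ with
$|n|<c$. By Lemma \ref{L:type}, it acts on $Y_{m-j}$ by $\lambda^{2j-n}$ for $j<m$,
and on $Y_0$ as on a quotient of $\F_q(2m-n)$.

The weights of an $SL_2(q)$-module as in Lemma \ref{L:strings} sum to zero. If $Y_0=1$,
this gives $n=m-1$. The same equation rules out $n=2m$. So if $Y_0\ne1$, then
$\F_q(2m-n)$ is simple, $|Y_0|=q$, and $n=m$. In both cases $S^\circ=S_n(q)$. Up to a
diagonal automorphism, the action of $SL_2(q)$ on $A$ agrees with that in Section
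\ref{S:review} on the Borel subgroup. By Lemma \ref{L:res}(b), the two actions are
equal.

Set $T^\circ=\gen{\im\gamma,\im\gamma^*}$ and $D^\circ=C_S(T^\circ)$. Then $T^\circ$
centralizes $S/S^\circ$ and has no nontrivial fixed points on $S^\circ$. So
$S=S^\circ\times D^\circ$ and $E^*=A\times D^\circ$. For a generator $\lambda$ of
$\F_p^\times$, set $\delta=\gamma(\lambda)^2\gamma^*(\lambda)$. It centralizes
$Y_{-1}$ and $D^\circ$, and acts on $A$ as $\lambda^{2m-n}\ne1$. Thus it centralizes
$X_{E^*}/\Inn(E^*)$, and $X_{E^*}=\Inn(E^*)C_{X_{E^*}}(\delta)$ normalizes
$C_{E^*}(\delta)=D^\circ$. So $X_{E^*}$ is the direct product of its restriction to
$A$ and $\Inn(D^\circ)$.

\step{Step 5} If $AD\notin\cale$, set $T^\circ=\im\gamma$ and $D^\circ=D$. In either
case, $S^\circ=[S,T^\circ]$ commutes with $D^\circ=C_S(T^\circ)$. We claim that for
each $E'\in\cale\smallsetminus\{E,AD\}$,
\begin{equation}\label{E:split}
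\parbox{0.8\textwidth}{$S^\circ\le E'$, and $X_{E'}=\Inn(E')X'$ for a subgroup $X'$
which contains $\gamma'|_{E'}$, centralizes $S^\circ$, and normalizes
$E'\cap D^\circ$.}
\end{equation}

If $E'$ is natural, then $S^\circ\le D'$ and $V'\le[D^\circ,\gamma']\le D^\circ$ by
Step 2, and we take $X'=K'$. Otherwise, $T^\circ$ centralizes $S/E'$ by Step 3, and
hence centralizes $X_{E'}/\Inn(E')$. Take $X'=C_{X_{E'}}(T^\circ)$. It maps onto
$X_{E'}/\Inn(E')$, and normalizes both $[E',T^\circ]=S^\circ$ and $E'\cap D^\circ$. It
is generated by the conjugates of its Sylow $p$-subgroup $\Aut_{D^\circ}(E')$, and so
centralizes $S^\circ$. This proves \eqref{E:split}.

If $AD\notin\cale$, then $Y_0\le Z(S)$ is centralized by $X_E$, and by all other
$X_{E'}$ by \eqref{E:split}. So $Y_0=1$ by \eqref{E:core}. Hence
$S=S^\circ\times D^\circ$ and $S^\circ=S_n(q)$ in all cases. Up to inner
automorphisms, the generators of $\calf_0$ belonging to $E$ and $AD$ act only on the
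first factor, and all others act only on the second. The system generated on
$S^\circ$ is $\mathcal P_n(q)$ if $AD\notin\cale$, and is $\mathcal R_n(q)$ or
$\mathcal Q_n(q)$ otherwise.

\step{Step 6} Let $E_1,\dots,E_r$ be the nonnormal members of $\cale$. By Step 2,
$S_j^\circ\le D_i^\circ$ for $i\ne j$. In particular, the subgroups $A_iD_i$ are
distinct. Applying Step 5 to each $E_i$ gives
	\[ S=S_1^\circ\times\dots\times S_r^\circ\times S_0,\qquad
	\calf_0=\calf_1\times\dots\times\calf_r\times\calf', \]
where $S_0=\bigcap D_i^\circ$ and each $\calf_i$ is polynomial. The system $\calf'$ is
generated by the restrictions to $S_0$ of the automizers and tori of the remaining
members of $\cale$. These members are normal in $S$, and give rank one data over
$S_0$. By Step 1 and \eqref{E:core}, the hypotheses of Theorem \ref{T:Lie} hold. So
$\calf'$ is a product of systems of Lie type and rank at least two.

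By Proposition \ref{P:poly}, $\calf_0$ is a product of saturated fusion systems, and
hence is saturated \cite[I.6.6]{AKO}. So $\calf_0=O^{p'}(\calf)$ by Proposition
\ref{P:facts}(d).
\end{proof}

\begin{proof}[Proof of Corollaries \ref{CorB} and \ref{CorC}]
A reduced system is a product as stated, by Theorem \ref{ThA}. Conversely, products
of reduced systems are reduced \cite[\S3]{AOV}, and polynomial systems are reduced by
Proposition \ref{P:poly}. For a simple group of Lie type and rank at least two,
$O_p(\calf)$ is normalized by all minimal parabolic subgroups, and so is trivial. The
other two conditions follow as in Proposition \ref{P:poly}. A simple system over a
nonabelian group is reduced, and has no proper direct factors. This proves Corollary
\ref{CorB}(a).

The composition factors of $\calf$ are simple systems over sections of $S$, and those
over abelian groups are realizable. Broto, M\o ller, Oliver and Ruiz proved that a
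saturated fusion system is realizable if all its composition factors are
\cite[Corollary B and the remarks after it]{BMOR}. This gives Corollary \ref{CorB}(b).

A nonabelian group of order $p^N$ has class at most $N-1$. The equation
$q^{n+2}=p^N$ has one solution $q$ when $n+2$ divides $N$, and none otherwise. There
are two polynomial systems for $n=2$, and three for $n\ge3$. Corollary \ref{CorC}
follows.
\end{proof}

We finish with a comment on the bound for $p$. We do not claim that the constant $7$
is optimal, but the bound must grow linearly with $c$. For $p\ge7$, the alternating
group $A_{p^2}$ has Sylow $p$-subgroup $C_p\wr C_p$, whose class and sectional rank
are both $p$. Its fusion system satisfies $O_p(\calf)=1$. The base of the wreath
product is essential, and its automizer has $A_p$ as a composition factor. So the
conclusion of Theorem \ref{ThA} fails for $c=p$. The exotic systems of Ruiz and
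Viruel \cite{RV} show that it also fails for $c=2$ and $p=7$.

\end{document}
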